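\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb}
\allowdisplaybreaks
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\HH{\mathbb{H}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fn{\mathfrak{n}}
\newcommand\one{\mathbf{1}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Absence of embedded eigenvalues on symmetric spaces]{Carleman Inequalities on Symmetric Spaces and Absence of Embedded Eigenvalues for Schr\"odinger Operators with $L^p$ Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{58J50, 35B60, 35J10, 43A85}

\begin{abstract}
We prove that on an $n$-dimensional Riemannian symmetric space $X$ of noncompact type, of any rank, the operator $\Delta+V$ has no eigenvalue in the interior of its essential spectrum if $V\in L^p(X)$ for some $n/2<p<\infty$. The potential may be large and complex. On $\RR^n$ the same statement is false for every $p>(n+1)/2$. The proof rests on a Carleman inequality from $L^q$ to $L^{q'}$ in which $q$ may be arbitrarily close to $2$, and which comes from the exponential decay of kernels forced by the symmetries of $X$. As applications, we obtain absolute continuity and asymptotic completeness for real potentials, and we show that complex eigenvalues cannot accumulate inside the essential spectrum.
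\end{abstract}

\maketitle

\section{Introduction}

Let $X=G/K$ be a Riemannian symmetric space of noncompact type and dimension $n\geq2$, and let $\Delta\geq0$ be its Laplacian. The spectrum of $\Delta$ is $[|\rho|^2,\infty)$, where $\rho$ is the half sum of the positive roots, and we put $L=\Delta-|\rho|^2$. On the real hyperbolic space $\HH^n$ one has $|\rho|=(n-1)/2$. Our question is which potentials $V\in L^p(X)$ allow a nonzero square integrable solution of
$$(L+V)u=\lambda u,\qquad \lambda>0.$$

On $\RR^n$ the question begins with the example of von Neumann and Wigner, a potential of size $O(1/|x|)$ with a positive eigenvalue, and with Kato's theorem \cite{Kato}, which excludes such eigenvalues when $V=o(1/|x|)$. Ionescu--Jerison \cite{IJ} excluded them for $V\in L^{n/2}$, and Koch--Tataru \cite{KT} for $V\in L^{(n+1)/2}$. The last exponent is optimal: there are bounded potentials, concentrated near a line, which have a positive eigenvalue and lie in $L^p$ for all $p>(n+1)/2$; see \cite{IJ, FS}.

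We show that on $X$ no such threshold exists. Throughout, $r(x)=d(o,x)$ is the distance to the origin $o=eK$, and
\begin{equation}\label{eq:exponents}
\frac n2<p<\infty,\qquad q=\frac{2p}{p+1},\qquad \frac1q-\frac1{q'}=\frac1p .
\end{equation}

\begin{theorem}\label{thm:main}
Let $V\in L^p(X)$ be complex valued and let $\lambda>0$. Suppose that $u\in H^1(X)$ and that $(L+V-\lambda)u$ is an $L^q$ function supported in the ball $\{r\leq R\}$. Then $u$ is supported in the same ball. In particular, $L+V$ has no eigenvalue in $(0,\infty)$.
\end{theorem}

There is no condition on the size of $V$ and no pointwise condition at infinity. A bounded potential in some $L^p$ with $p<\infty$ is always covered, since it lies in every larger Lebesgue exponent. The case $p=\infty$ fails even for $V=O(1/r)$, because the radial part of $L$ on $\HH^3$ is conjugate to $-d^2/dr^2$ and the example of von Neumann and Wigner carries over. We do not treat the endpoint $p=n/2$ or the threshold $\lambda=0$.

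If $u\in H^1(X)$ and $0<(n-2)\beta<4$, or $n=2$ and $\beta>0$, then $|u|^\beta\in L^p$ for some $p>n/2$ by Sobolev embedding. So Theorem \ref{thm:main} gives the following.

\begin{corollary}
For these $\beta$ and for $\lambda>0$, the equations $Lu-\lambda u=\pm|u|^\beta u$ have no nonzero solution in $H^1(X)$.
\end{corollary}

The idea behind Theorem \ref{thm:main} is taken from Chen \cite{Chen}. He showed that on $\HH^n$, $n\geq3$, the resolvent is uniformly bounded from $L^q$ to $L^{q'}$ with $q$ as close to $2$ as one likes. The reasons are the exponential decay of the spectral measure \cite{CH} and the Kunze--Stein phenomenon \cite{Cowling}. Interpolating an exponentially small kernel bound with a poor $L^2$ bound still leaves exponential decay, for every $q<2$. Chen deduced that $L+V$ has no eigenvalues when $\|V\|_p$ is small.

For large $V$ the resolvent is not enough. One needs the same estimate with exponential weights of arbitrary strength. Write $x=\nu\exp(-a)o$ in Iwasawa coordinates, with $\nu\in N$ and $a=a(x)\in\fa$. For a unit vector $h$ in the open positive Weyl chamber $\fa^+$, let $s=h\cdot a$ be the associated Busemann function.

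\begin{theorem}\label{thm:carleman}
There are $\kappa,\gamma>0$, depending only on $X$ and $p$, with the following property. Given $\lambda>0$, a unit vector $h\in\fa^+$ and $0<\eta\leq\kappa$, there is a constant $C$ such that
\begin{equation}\label{eq:carleman}
\|e^{\tau s+\psi(a)}u\|_{L^{q'}(X)}\leq C\tau^{-\gamma}\|e^{\tau s+\psi(a)}(L-\lambda)u\|_{L^q(X)}
\end{equation}
for all $\tau\geq3\eta$, all bounded $\kappa$-Lipschitz functions $\psi:\fa\to\RR$, and all $u$ with $e^{(\tau+\eta)r}u\in L^2$ and $e^{(\tau+\eta)r}(L-\lambda)u\in L^q$.
\end{theorem}

The weight destroys the invariance under $G$, so neither spherical functions nor the Kunze--Stein inequality apply to \eqref{eq:carleman}. We construct instead an approximate left inverse of the weighted operator which commutes with $N$. This invariance alone makes its kernel decay exponentially in $a$, by a quantitative form of the Mautner argument familiar from \cite{HM}. Chen's interpolation can then be carried out. The function $\psi$ records the spare decay. Its Lipschitz constant does not depend on $\tau$, so each use of \eqref{eq:carleman} improves the decay rate of an eigenfunction by a fixed amount.

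Embedded eigenvalues in negative curvature have been studied by Mazzeo \cite{Mazzeo}, Donnelly--Garofalo \cite{DG}, Ito--Skibsted \cite{IS} and Borthwick--Marzuola \cite{BM}, among others. Those results rest on $L^2$ identities and need pointwise control of the perturbation at infinity. For the free Laplacian, we refer to \cite{GL} for further $L^q$ estimates on $\HH^n$, and to \cite{MV, Strohmaier, Kaizuka, HHH} for the resolvent and the spectral projectors in higher rank. To our knowledge, the smallness theorem of \cite{Chen} was the only result of this kind under a pure $L^p$ hypothesis, and Theorem \ref{thm:main} is new already on $\HH^n$. The general plan, superexponential decay followed by unique continuation from infinity, is that of Froese--Herbst \cite{FH} and of \cite{IJ, KT}.

We give two applications. In both, $L+V$ is defined by its quadratic form on $H^1(X)$. The first is a counterpart of the Agmon--Kato--Kuroda theorem \cite{Agmon, IoS}.

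\begin{theorem}\label{thm:real}
Let $V\in L^p(X)$ be real. For every compact interval $I\subset(0,\infty)$,
$$\sup_{\Re z\in I,\ 0<|\Im z|\leq1}\|(L+V-z)^{-1}\|_{L^q\to L^{q'}}<\infty.$$
The spectrum of $L+V$ in $(0,\infty)$ is purely absolutely continuous, and the wave operators for the pair $L$, $L+V$ exist and are complete.
\end{theorem}

The second contrasts with an example of B\"ogli \cite{Bogli}. For $p>n$ she found potentials in $L^p(\RR^n)$ whose eigenvalues accumulate at every point of $[0,\infty)$.

\begin{theorem}\label{thm:complex}
If $V\in L^p(X)$ is complex valued, no point of $(0,\infty)$ is a limit of eigenvalues of $L+V$.
\end{theorem}

The steps of the proof of Theorem \ref{thm:main} fit together as shown below.
$$\begin{array}{ccc}
\mbox{Spectral measure, Kunze--Stein} && \mbox{Convexity, $N$-invariance}\\
\Downarrow&&\Downarrow\\
\mbox{Weighted resolvent estimate} && \mbox{Carleman estimate}\\
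\Downarrow&&\Downarrow\\
\mbox{Decay at some rate}&\Longrightarrow&\mbox{Decay at every rate, then vanishing}
\end{array}$$

Section 2 collects the facts about $X$ and proves the resolvent estimate. Section 3 shows that, for the free equation, decay of the right hand side passes to an $L^2$ solution. Theorem \ref{thm:carleman} is proved in Sections 4 and 5, and the spectral theorems in Section 6. Two geometric lemmas are left to the appendix.

\section{Spectral measure and resolvent on symmetric spaces}

Our reference for the structure of $X$ and for spherical functions is \cite{Helgason}. Let $\ell=\dim\fa$, and identify $\fa$ with its dual. The positive roots $\alpha$ have multiplicities $m_\alpha$, and $2\rho=\sum m_\alpha\alpha$. Each $x\in X$ lies in $K\exp(-x^+)o$ for a unique $x^+\in\overline{\fa^+}$, and $|x^+|=r(x)$. The map $a:X\to\fa$ is $N$-invariant and $1$-Lipschitz, so $|s|\leq|a|\leq r$.

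In Iwasawa coordinates the volume is $e^{2\rho\cdot a}\,da\,d\nu$. The unitary map $u\mapsto e^{\rho\cdot a}u$ onto $L^2(da\,d\nu)$ turns $L$ into
\begin{equation}\label{eq:horo}
L=-\sum_{j=1}^\ell\partial_{a_j}^2-\sum_{i=1}^{n-\ell}e_i^2,\qquad e_i=e^{-\alpha_i\cdot a}Z_i .
\end{equation}
Here $(Z_i)$ is an orthonormal basis of $\fn$ made of root vectors, viewed as left invariant fields on $N$, and $\alpha_i$ is the root of $Z_i$. The $e_i$ are antisymmetric. Moreover $[h\cdot\nabla_a,e_i]=-(\alpha_i\cdot h)e_i$, and $[e_i,e_k]$ is a linear combination of the $e_l$ with constant coefficients.

Fix $\lambda>0$ and write $P=L-\lambda$ and $R(z)=(L-z)^{-1}$. By \eqref{eq:exponents} we have $H^1\subset L^{q'}$ and $L^q\subset H^{-1}$, and multiplication by $V\in L^p$ maps $L^{q'}$ to $L^q$.

We call a kernel \emph{Gaussian at scale} $t\in(0,2]$ if it is bounded by $Ct^{-n/2}e^{-d(x,y)^2/(Ct)}$. The kernel of $e^{-tP}$ is Gaussian at scale $t$, and so is $t^{1/2}$ times its gradient \cite{CLY}. Multiplication by $e^{b\,d(x,y)}$ with $b^2t\lesssim1$ preserves this property. Since balls grow at most exponentially, such a kernel maps $L^{q_1}$ to $L^{q_2}$, for $q_1\leq q_2$, with norm $O(t^{-\frac n2(1/q_1-1/q_2)})$. If $u\in L^2$ and $Pu\in L^q$, then
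\begin{equation}\label{eq:heat}
u=e^{-tP}u+\int_0^te^{-t'P}Pu\,dt'.
\end{equation}

We also use Sogge's estimate \cite{Sogge} for unit spectral windows:
\begin{equation}\label{eq:sogge}
\|\one_{[k,k+1)}(\sqrt L)\|_{L^2\to L^{q'}}\lesssim(1+k)^\sigma,\qquad 2\sigma=\max\Big(\frac np-1,\frac{n-1}{2p}\Big)<1 .
\end{equation}
It is stated for compact manifolds, but it is a local result. A unit window is dominated by a multiplier whose Fourier transform has small support. By finite speed of propagation, the kernel of that multiplier agrees locally with the one on a compact quotient of $X$, which exists by \cite{Borel}. One then sums over small balls, using $q'\geq2$.

The spherical functions $\Phi_\xi(x)=\int_Ke^{(i\xi-\rho)\cdot a(kx)}\,dk$ satisfy $|\Phi_\xi|\leq e^{|\Im\xi|r}\Phi_0$ and $\Phi_0\lesssim(1+r)^Ce^{-\rho\cdot x^+}$. The volume density in polar coordinates is $O(e^{2\rho\cdot x^+})$, and $\rho\cdot x^+\geq cr$. The spectral measure of $L$ is convolution with
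\begin{equation}\label{eq:dE}
dE_L(\mu)=C\mu^{\ell/2-1}\int_{S^{\ell-1}}\frac{\Phi_{\sqrt\mu\,\omega}}{\mathbf c(\sqrt\mu\,\omega)\,\mathbf c(-\sqrt\mu\,\omega)}\,d\omega .
\end{equation}
The Plancherel density $1/(\mathbf c(\xi)\mathbf c(-\xi))$ is holomorphic near $\fa$ and grows polynomially on $\fa$. Finally, for $K$-invariant $F$ we have the Kunze--Stein inequality
\begin{equation}\label{eq:KS}
\|f*F\|_{q'}\lesssim\Big(\int_X|F|^{q'/2}\Phi_0\Big)^{2/q'}\|f\|_q .
\end{equation}
As in \cite{APV}, it follows by interpolation between Herz's bound \cite{Herz} for $q=2$ and the trivial bound for $q=1$.

The next statement is Chen's argument at a fixed energy, with the spare exponential decay retained.

\begin{proposition}\label{prop:resolvent}
There are $\varepsilon>0$ and a disc $\mathbb D$ centred at $\lambda$ such that $dE_L(\mu)$, from the real axis, and $R(z)$, from the upper half plane, extend holomorphically to $\mathbb D$ as operators $L^q\to L^{q'}$. If $u\in H^1$ and $Pu\in L^q$, then
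\begin{equation}\label{eq:start}
\|e^\psi u\|_{q'}\leq C\|e^\psi Pu\|_q
\end{equation}
for all bounded $\varepsilon$-Lipschitz functions $\psi$ on $X$.
\end{proposition}

\begin{proof}
Since $q'>2$, the integral in \eqref{eq:KS} is finite for $F=e^{2\varepsilon r}\Phi_0$ when $\varepsilon$ is small. By \eqref{eq:dE}, the kernel of $dE_L(\mu)$ is holomorphic and $O(e^{\varepsilon r}\Phi_0)$ on a small disc $|\mu-\lambda|\leq2\delta$. For $\Im z>0$ write
\begin{equation}\label{eq:split}
R(z)=\int_0^1e^{-t(L-z)}\,dt+\int_0^\infty\frac{e^{z-\mu}}{\mu-z}\,dE_L(\mu)\,d\mu .
\end{equation}
The first term is entire. Even after its kernel is multiplied by $e^{\varepsilon d(x,y)}$, it maps $L^q$ to $L^{q'}$, because $t^{-n/(2p)}$ is integrable. In the second term, replace $[\lambda-2\delta,\lambda+2\delta]$ by the lower semicircle with these endpoints. The resulting kernel is holomorphic and $O(e^{\varepsilon r}\Phi_0)$ on $\mathbb D=\{|z-\lambda|<\delta\}$. So \eqref{eq:KS} gives the extension, and it shows that $e^\psi R(\lambda+i0)e^{-\psi}$ is bounded from $L^q$ to $L^{q'}$ uniformly in $\psi$.

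Lastly, $R(\lambda+i\theta)Pu=u+i\theta R(\lambda+i\theta)u\to u$ in $L^2$ as $\theta\downarrow0$, since $L$ has no eigenvalues. Thus $u=R(\lambda+i0)Pu$, and \eqref{eq:start} follows.
\end{proof}

\section{Decay estimates for the free equation}

Outgoing waves decay exponentially in $L^{q'}$, so Proposition \ref{prop:resolvent} cannot tell them from eigenfunctions. The distinction is made by the virial argument of \cite{FH}. It needs a positive commutator, which must survive near the walls of the Weyl chamber.

Let $\Theta=r^2/2$ and $W=\operatorname{div}\nabla\Theta$. The operator $A=\nabla\Theta\cdot\nabla+W/2$ is antisymmetric.

\begin{lemma}\label{lem:virial}
For real $f\in H^2(X)$ with compact support, $2\langle Lf,Af\rangle\geq\langle Lf,f\rangle$.
\end{lemma}

\begin{proof}
The function $\Theta$ is smooth. Its Hessian has the eigenvalue $1$ with multiplicity $\ell$, and the eigenvalues $(\alpha\cdot x^+)\coth(\alpha\cdot x^+)\geq1$ with multiplicities $m_\alpha$. Hence
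$$W=\ell+\sum m_\alpha(\alpha\cdot x^+)\coth(\alpha\cdot x^+).$$
The derivative of $t\coth t$ has modulus at most $1$. For a unit vector $v\in\fa$ with Weyl conjugate $v^+\in\overline{\fa^+}$, we have $\sum m_\alpha|\alpha\cdot v|=2\rho\cdot v^+\leq2|\rho|$. Therefore $|\nabla W|\leq2|\rho|$. Integration by parts gives
\begin{align*}
2\langle Lf,Af\rangle&=2\int\operatorname{Hess}\Theta(\nabla f,\nabla f)+\int f\,\nabla W\cdot\nabla f\\
&\geq2\|\nabla f\|_2^2-2|\rho|\,\|f\|_2\|\nabla f\|_2\geq\|\nabla f\|_2^2-|\rho|^2\|f\|_2^2.\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:decay}
If $u\in L^2$ and $e^{\tau_1r}Pu\in L^q$, then $e^{\tau r}u\in L^2$ for all $0<\tau<\tau_1$.
\end{proposition}

\begin{proof}
Use \eqref{eq:heat} with $t=1$. The integral term lies in $e^{-\tau_1r}L^2$, and so does $Pe^{-P}u$. We may therefore replace $u$ by $e^{-P}u$, and assume that $u\in H^2$ and $(1+r)e^{\tau r}Pu\in L^2$. We may also assume that $u$ is real.

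Choose a smooth nonincreasing $\chi$ on $[0,\infty)$, compactly supported and equal to $1$ on $[0,1]$, with $|t\chi'(t)|\leq\lambda/(4\tau^2)$. This is possible because $dt/t$ has infinite mass. Let $\chi_0$ be smooth and nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $m\geq2$ define a bounded weight $\varphi(r)$ by $\varphi(0)=0$ and $\varphi'=\tau\chi_0(r)\chi(r/m)$.

Put $b=\varphi'/r$, $f=e^\varphi u$ and $g=e^\varphi Pu$. Then
$$g=(L-\lambda-\varphi'^2)f+(2bA+rb')f,$$
and the operator $2bA+rb'$ is antisymmetric. Suppose first that $u$ has compact support. Pairing with $f$ gives
\begin{equation}\label{eq:pair}
\langle Lf,f\rangle=\langle g,f\rangle+\int(\lambda+\varphi'^2)f^2 .
\end{equation}
Next pair with $2Af$. For radial $\beta$ we have $2\langle\beta f,Af\rangle=-\int r\beta'f^2$. Using Lemma \ref{lem:virial} and \eqref{eq:pair}, and dropping $4\int b\,|Af|^2\geq0$, we get
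$$\int\big(\lambda+(r\varphi'^2)'-r(rb')'\big)f^2\leq\langle g,2Af-f\rangle .$$

By the choice of $\chi$, $(r\varphi'^2)'\geq-\lambda/2$. Also $r(rb')'=O(1/(1+r))$ uniformly in $m$. So the bracket is bounded below, and it exceeds $\lambda/4$ outside a ball independent of $m$. Moreover $|Af|\lesssim(1+r)(|f|+|\nabla f|)$, and $\|\nabla f\|_2\lesssim\|f\|_2+\|g\|_2$ by \eqref{eq:pair}. We conclude that, uniformly in $m$,
\begin{equation}\label{eq:FH}
\|e^\varphi u\|_2\lesssim\|u\|_2+\|(1+r)e^\varphi Pu\|_2 .
\end{equation}

For general $u$, apply this to $\chi(r/m')u$ and let $m'\to\infty$. Since $\Delta r$ is bounded for $r\geq1$, we have $(1+r)[\Delta,\chi(r/m')]u\to0$ in $L^2$. As $\varphi$ is bounded, \eqref{eq:FH} persists. Now let $m\to\infty$.
\end{proof}

\section{Carleman estimates near a horosphere}

In this section and the next, constants may depend on $p,\lambda,h,\eta$. They do not depend on $\tau\geq3\eta$, nor on the parameters $j\in\mathbb Z$ and $\epsilon>0$ below. We work in the picture \eqref{eq:horo}, write $\partial_s=h\cdot\nabla_a$ and $\nabla=(\nabla_a,e_1,e_2,\dots)$, and let $\|\cdot\|$ be the $L^2$ norm.

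We make the weight $\tau s$ convex near the horosphere $s=j$ by setting
$$w=\cosh(\eta(s-j)),\qquad\varphi=\tau s+\log w,\qquad M=e^\varphi Pe^{-\varphi}=M_++M_-.$$
Here $M_+=L-\lambda-\varphi'^2$ is symmetric and $M_-=2\varphi'\partial_s+\varphi''$ is antisymmetric. The operators $M$ and $M^*=M_+-M_-$ are elliptic with domain $H^2$, and they commute with the action of $N$. Pairing $M_+f$ with $f$ shows that
\begin{equation}\label{eq:grad}
\|\nabla f\|\lesssim\tau^{-1}\|M_+f\|+\tau\|f\| .
\end{equation}

\begin{lemma}\label{lem:L2}
For $f\in H^2$,
\begin{equation}\label{eq:L2}
\|M_+f\|+\|M_-f\|+\tau\|w^{-1}f\|+\tau^{1/2}\sum_i\|e_if\|\lesssim\|Mf\| .
\end{equation}
\end{lemma}

\begin{proof}
With $\mathcal C(f)=2\Re\langle M_+f,M_-f\rangle$ we have
\begin{equation}\label{eq:squares}
\|Mf\|^2-\mathcal C(f)=\|M_+f\|^2+\|M_-f\|^2=\|M^*f\|^2+\mathcal C(f).
\end{equation}
For $f\in C_c^\infty$, and then by density, integration by parts in \eqref{eq:horo} gives
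\begin{equation}\label{eq:comm}
\mathcal C(f)=\int4\varphi''|\partial_sf|^2+(4\varphi'^2\varphi''-\varphi'''')|f|^2+4\varphi'\sum_i(\alpha_i\cdot h)|e_if|^2 .
\end{equation}
Now $2\tau/3\leq\varphi'\leq4\tau/3$, $\varphi''=\eta^2w^{-2}$ and $|\varphi''''|\leq4\eta^2\varphi''$. So the coefficient of $|f|^2$ is at least $\tau^2\eta^2w^{-2}$. Since every $\alpha_i\cdot h$ is positive, \eqref{eq:L2} follows.
\end{proof}

The commutator has the wrong sign for $M^*$. Part of the estimate nevertheless survives on the range of $M$, and this is what lets us reach all $p>n/2$.

\begin{lemma}\label{lem:range}
If $f\in H^4$ and $g=Mf$, then $\|M_+g\|\lesssim\|M^*g\|+\tau\|g\|$.
\end{lemma}

\begin{proof}
For bounded $\tau$ this is the usual elliptic estimate, so let $\tau$ be large. By density we may take $f\in C_c^\infty$. The commutation relations after \eqref{eq:horo} show that $[M,e_i]$ and $[M^*,e_i]$ have the form $\sum_kD_{ik}e_k$, where the $D_{ik}$ are first order operators with
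$$\|D_{ik}v\|+\|D_{ik}^*v\|\lesssim\|\nabla v\|+\tau\|v\|.$$

Put
$$\mathcal N=\sum_i\|Me_if\|,\qquad\Xi=\tau^{-1}\mathcal N+\tau^{1/2}\|g\| .$$
Apply \eqref{eq:L2} to $f$ and to $e_if$, and \eqref{eq:grad} to $e_if$. This gives
$$\|e_i^2f\|\lesssim\tau^{-1/2}\mathcal N,\qquad\|\nabla e_if\|+\tau\|e_if\|\lesssim\Xi .$$
Hence $Me_if=e_ig+O(\Xi)$ in $L^2$, and $\|e_ig\|\lesssim\mathcal N+\Xi$. It follows that
\begin{align*}
\|Me_if\|^2&=\langle M^*e_ig,e_if\rangle+O(\Xi\mathcal N)\\
&=-\langle M^*g,e_i^2f\rangle+\langle[M^*,e_i]g,e_if\rangle+O(\Xi\mathcal N).
\end{align*}
The commutator term equals $\sum_k\langle e_kg,D_{ik}^*e_if\rangle$, which is $O((\mathcal N+\Xi)\Xi)$. Summing over $i$,
$$\mathcal N^2\lesssim\tau^{-1/2}\mathcal N\|M^*g\|+(\mathcal N+\Xi)\Xi .$$

For large $\tau$ the contribution of $\tau^{-1}\mathcal N$ to $\Xi$ is absorbed on the left. We obtain $\tau^{1/2}\mathcal N\lesssim\|M^*g\|+\tau\|g\|$, and so the same bound for $\tau^{1/2}\|e_ig\|$. By \eqref{eq:comm} and \eqref{eq:grad},
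$$\mathcal C(g)\lesssim\tau^{-2}\|M_+g\|^2+\tau^2\|g\|^2+\|M^*g\|^2 .$$
Inserting this in the second identity of \eqref{eq:squares} finishes the proof.
\end{proof}

Define
$$Y_\epsilon=w^{-1}(M^*M+\epsilon)^{-1}M^*,$$
which is bounded on $L^2$, and regard it again as an operator on $X$. It commutes with $N$. Since $M$ is injective, the spectral theorem gives
\begin{equation}\label{eq:left}
Y_\epsilon Mv\to w^{-1}v\quad\mbox{in $L^2$ as $\epsilon\to0$, for every $v\in H^2$.}
\end{equation}

\begin{proposition}\label{prop:Y}
There is $\gamma_1>0$, depending only on $n$ and $p$, such that $\|Y_\epsilon\|_{L^2\to L^2}\lesssim1$ and $\|Y_\epsilon\|_{L^q\to L^{q'}}\lesssim\tau^{-\gamma_1}$.
\end{proposition}

\begin{proof}
Let $\Lambda=|L-\tau^2|+\tau$. Since $\lambda+\varphi'^2-\tau^2=O(\tau)$, we have $\|\Lambda v\|\lesssim\|M_+v\|+\tau\|v\|$. We claim that $\Lambda Y_\epsilon$ and $\Lambda Y_\epsilon^*$ are uniformly bounded on $L^2$.

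First let $f=(M^*M+\epsilon)^{-1}M^*v$, so that $\|Mf\|\leq\|v\|$. By \eqref{eq:L2}, the norms $\|M_\pm f\|$ and $\tau\|w^{-1}f\|$ are $O(\|v\|)$. The formula for $M_-$ then gives $\|\partial_sf\|\lesssim\|v\|$. As $|[M_+,w^{-1}]f|\lesssim w^{-1}(|\partial_sf|+|f|)$, we get $\|\Lambda w^{-1}f\|\lesssim\|v\|$.

Next, $Y_\epsilon^*v=g$, where $g=Mf$ and now $f=(M^*M+\epsilon)^{-1}w^{-1}v\in H^4$. Here $\|M^*g\|\leq\|v\|$. By \eqref{eq:L2},
$$\|g\|^2\leq|\langle v,w^{-1}f\rangle|\lesssim\tau^{-1}\|v\|\,\|g\| .$$
So $\tau\|g\|\lesssim\|v\|$, and Lemma \ref{lem:range} gives $\|\Lambda g\|\lesssim\|v\|$. This proves the claim, and with it the $L^2$ bound.

By complex interpolation, $\Lambda^{1/2}Y_\epsilon\Lambda^{1/2}$ is uniformly bounded on $L^2$. Therefore \eqref{eq:sogge} yields
\begin{align*}
\|Y_\epsilon\|_{L^q\to L^{q'}}&\lesssim\|\Lambda^{-1/2}\|^2_{L^2\to L^{q'}}=\|\Lambda^{-1}\|_{L^q\to L^{q'}}\\
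&\lesssim\sum_{k\geq0}\frac{(1+k)^{2\sigma}}{(k+\tau)(1+|k-\tau|)}\lesssim\tau^{2\sigma-1}\log(2+\tau).
\end{align*}
Any $\gamma_1\in(0,1-2\sigma)$ will do.
\end{proof}

\section{Carleman estimates on the whole space}

The operator $Y_\epsilon$ is useful only near $s=j$, since $w$ grows exponentially. We now show that $N$-invariance produces enough decay to pay for this growth.

Divide $\fa$ into unit cubes $Q$, with one edge parallel to $h$, so that $s$ ranges over some $[j,j+1)$ on each $Q$. Let $\one_Q$ denote the indicator function of $\{x:a(x)\in Q\}$. Put
$$t=(1+\tau)^{-2},\qquad S=e^{\tau s}e^{-tP}e^{-\tau s}.$$
The kernel of $S$ is Gaussian at scale $t$, and so is $t^{1/2}$ times its gradient. Given $Q$, use the corresponding $j$ to define $w$ and $Y_\epsilon$, and set $T=SY_\epsilon wS$.

\begin{proposition}\label{prop:off}
There are $\kappa,\gamma>0$, depending only on $X$ and $p$, such that for all cubes $Q,Q'$ at distance $D$,
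$$\|\one_QT\one_{Q'}\|_{L^q\to L^{q'}}\lesssim\tau^{-\gamma}e^{(\eta-3\kappa)D}.$$
\end{proposition}

\begin{proof}
If $a(y)\in Q'$, then $w(z)\lesssim e^{\eta D}e^{\eta d(z,y)}$. So the kernel of $wS\one_{Q'}$ is $e^{\eta D}$ times a Gaussian kernel. Proposition \ref{prop:Y} gives
\begin{equation}\label{eq:nogain}
\|\one_QT\one_{Q'}\|_{L^2\to L^2}\lesssim e^{\eta D},\qquad\|\one_QT\one_{Q'}\|_{L^q\to L^{q'}}\lesssim\tau^{-\gamma_1}e^{\eta D}.
\end{equation}

The kernel of $T$ is $T(x,y)=\langle Y_\epsilon(wS(\cdot,y)),S(x,\cdot)\rangle$. It satisfies $T(\nu x,\nu y)=T(x,y)$ for $\nu\in N$. Put $\mathcal B=\tau^ne^{\eta D}$, and consider only points $y,y_i$ lying over $Q'$. A Gaussian bump at scale $t$ has $L^2$ norm $O(\tau^{n/2})$. Hence
\begin{equation}\label{eq:lip}
|\nabla_xT(x,y)|+|\nabla_yT(x,y)|\lesssim\tau\mathcal B .
\end{equation}
By Schur's test, the Gram matrix of such bumps centred at $1$-separated points has norm $O(\tau^n)$. Hence, for $1$-separated families $(x_i)$ and $(y_i)$,
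\begin{equation}\label{eq:bessel}
\sum_i|T(x_i,y)|^2+\sum_i|T(x,y_i)|^2\lesssim\mathcal B^2 .
\end{equation}

Let $a(x)\in Q$ and $a(y)\in Q'$. The roots span $\fa$, so some positive root $\alpha$ has $b=|\alpha\cdot(a(x)-a(y))|\geq c_0D$, where $c_0>0$ depends only on $X$. Suppose that $\alpha\cdot(a(x)-a(y))=b$. In the other case, exchange the roles of $x$ and $y$.

Lemma \ref{lem:separate} provides a one-parameter subgroup $\nu_\theta$ of $N$ which moves $y$ at unit speed, and for which the points $x_i=\nu_{\theta_i}x$, $\theta_i=iC_0e^{-b}$, are $1$-separated. By invariance and \eqref{eq:lip},
$$T(x_i,y)=T(x,\nu_{-\theta_i}y)=T(x,y)+O(\tau\mathcal B\,ie^{-b}).$$
Average over $1\leq i\leq J$, use \eqref{eq:bessel}, and take $J=\lceil e^{2b/3}\rceil$. This gives
$$|T(x,y)|\lesssim\mathcal B\,(J^{-1/2}+\tau Je^{-b})\lesssim\tau^{n+1}e^{(\eta-c_0/3)D}.$$

This is a bound from $L^1$ to $L^\infty$. Interpolating it with the $L^2$ bound in \eqref{eq:nogain}, we find
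$$\|\one_QT\one_{Q'}\|_{L^q\to L^{q'}}\lesssim\tau^{(n+1)/p}e^{(\eta-c_0/(3p))D}.$$
Finally, take the geometric mean of this estimate, with weight $\vartheta$, and the second estimate in \eqref{eq:nogain}, with weight $1-\vartheta$. Choose $\vartheta>0$ so small that $\gamma=(1-\vartheta)\gamma_1-\vartheta(n+1)/p$ is positive, and set $\kappa=\vartheta c_0/(9p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:carleman}]
Let $f=e^{\tau s}u$ and $g=e^{\tau s}Pu$. By \eqref{eq:heat},
$$f=S^2f+\int_0^{2t}e^{\tau s}e^{-t'P}e^{-\tau s}g\,dt'.$$
The integrand has a Gaussian kernel at scale $t'$, also after conjugation by $e^\psi$. So the integral contributes at most $C\tau^{n/p-2}\|e^\psi g\|_q$ to $\|e^\psi f\|_{q'}$. This is acceptable, because $\gamma<1-2\sigma\leq2-n/p$.

Fix a cube $Q$. The hypotheses give $wf\in L^2$ and $wg\in L^q$. Thus $v=wSf$ and $Mv=wSg$ belong to $L^2$, and $v\in H^2$ by ellipticity. By \eqref{eq:left}, $Tg=SY_\epsilon Mv$ converges to $S^2f$ in $L^{q'}$ as $\epsilon\to0$. Split $g=\sum_{Q'}\one_{Q'}g$ and apply Proposition \ref{prop:off}. Since $\eta\leq\kappa$ and $\psi$ is $\kappa$-Lipschitz,
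$$\|\one_Qe^\psi S^2f\|_{q'}\lesssim\tau^{-\gamma}\sum_{Q'}e^{-\kappa\operatorname{dist}(Q,Q')}\|\one_{Q'}e^\psi g\|_q .$$
Young's inequality on $\mathbb Z^\ell$ and the inclusion $\ell^q\subset\ell^{q'}$ now give \eqref{eq:carleman}.
\end{proof}

\section{Eigenvalues of Schr\"odinger operators with $L^p$ potentials}

\subsection*{Embedded eigenvalues}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $Pu=g_0-Vu$, where $g_0\in L^q$ is supported in $\{r\leq R\}$. The following absorption argument is used twice. Suppose that a family of weights $\phi$, uniformly bounded above on compact sets, satisfies
$$\|e^\phi u\|_{q'}\leq C\|e^\phi Pu\|_q,\qquad\|e^\phi u\|_{q'}<\infty,$$
with one constant $C$. Write $V=V_1+V_2$, with $C\|V_1\|_p\leq1/2$ and $V_2$ compactly supported. By H\"older's inequality,
\begin{equation}\label{eq:absorb}
\|e^\phi u\|_{q'}\leq2C\|e^\phi(g_0-V_2u)\|_q,
\end{equation}
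and the right hand side is bounded over the family.

Let $\tau_*$ be the supremum of those $\tau\geq0$ for which $e^{\tau r}u\in L^{q'}$. Apply \eqref{eq:start} and \eqref{eq:absorb} with $\phi=\varepsilon\min(r,m)$, and let $m\to\infty$. This shows that $\tau_*\geq\varepsilon$. By H\"older's inequality and Proposition \ref{prop:decay},
\begin{equation}\label{eq:apriori}
e^{\tau r}Pu\in L^q\quad\mbox{and}\quad e^{\tau r}u\in L^2\qquad\mbox{for all }\tau<\tau_* .
\end{equation}

Suppose that $\tau_*<\infty$. Take $\eta=\min(\kappa/3,\tau_*/5)$ and $\tau=\tau_*-2\eta$, so that $\tau\geq3\eta$ and $\tau+\eta<\tau_*$. By \eqref{eq:apriori}, Theorem \ref{thm:carleman} applies with $\psi=\kappa\min(\max(s,0),m)$. Using \eqref{eq:absorb} with $\phi=\tau s+\psi$ and letting $m\to\infty$, we obtain $e^{(\tau+\kappa)s}u\in L^{q'}$. This holds for every unit vector $h\in\fa^+$, and for every rotation of $u$ by an element of $K$. Lemma \ref{lem:cover} then gives $\tau_*\geq\tau+\kappa\geq\tau_*+\kappa/3$, which is absurd. Thus $\tau_*=\infty$.

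Now apply Theorem \ref{thm:carleman} with $\eta=\kappa$ and $\psi=0$. For all large $\tau$,
$$\|e^{\tau s}u\|_{q'}\leq C\tau^{-\gamma}\big(\|V\|_p\|e^{\tau s}u\|_{q'}+e^{\tau R}\|g_0\|_q\big),$$
and the left hand side is finite. Hence $\|e^{\tau(s-R)}u\|_{q'}$ stays bounded as $\tau\to\infty$, and $u=0$ on $\{s>R\}$. The open sets $\{x:h\cdot a(kx)>R\}$, with $k\in K$ and unit $h\in\fa^+$, cover $\{r>R\}$. So $u$ is supported in $\{r\leq R\}$. For an eigenfunction we may take $R=0$.
\end{proof}

\subsection*{Complex potentials}

Write $V^{1/2}=V/|V|^{1/2}$, with value $0$ where $V=0$, and
$$B(z)=|V|^{1/2}R(z)V^{1/2}.$$
The operator $|V|^{1/2}(L+1)^{-1/2}$ is compact on $L^2$, by Rellich's theorem and approximation of $|V|^{1/2}$ in $L^{2p}$. So $B(z)$ is compact for $\Im z>0$, and $\|B(iy)\|\to0$ as $y\to\infty$. By Proposition \ref{prop:resolvent}, $B$ continues holomorphically to $\mathbb D$. The continuation is still compact, because the compact operators form a closed subspace.

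\begin{proof}[Proof of Theorem \ref{thm:complex}]
By the analytic Fredholm theorem, $1+B(z)$ is invertible outside a discrete subset of $\mathbb D\cup\{\Im z>0\}$. If $(L+V)u=zu$ with $\Im z>0$ and $u\neq0$, then $|V|^{1/2}u$ is a nonzero element of the kernel of $1+B(z)$. So such eigenvalues do not accumulate at $\lambda$. The lower half plane is handled by complex conjugation, and the positive axis by Theorem \ref{thm:main}.
\end{proof}

\subsection*{Real potentials}

\begin{proof}[Proof of Theorem \ref{thm:real}]
We follow Agmon's scheme \cite{Agmon}. For $\Im z>0$, the operator $1+B(z)$ is injective because $L+V$ is self-adjoint. Suppose that $(1+B(\lambda+i0))v=0$ for some $\lambda>0$, and put $g=V^{1/2}v\in L^q$ and $u=-R(\lambda+i0)g\in L^{q'}$. Then $v=|V|^{1/2}u$ and $g=Vu$.

The function $\mu\mapsto\langle dE_L(\mu)g,g\rangle$ is nonnegative, and it is analytic near $\lambda$ by Proposition \ref{prop:resolvent}. At $\lambda$ it equals
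$$\pi^{-1}\Im\langle R(\lambda+i0)g,g\rangle=-\pi^{-1}\Im\langle u,Vu\rangle=0 .$$
So it is $O(|\mu-\lambda|^2)$. Consequently the second term of \eqref{eq:split}, applied to $g$, stays bounded in $L^2$ as $z=\lambda+i\theta\to\lambda$. The first term maps $L^q$ to $L^2$. Hence $u\in L^2$. Since $Pu=-Vu\in L^q$, in fact $u\in H^1$. Theorem \ref{thm:main} gives $u=0$, and so $v=0$.

By the Fredholm alternative and continuity, $(1+B(z))^{-1}$ is bounded for $\Re z\in I$ and $0\leq\Im z\leq1$. The identity
$$(L+V-z)^{-1}=R(z)-R(z)V^{1/2}(1+B(z))^{-1}|V|^{1/2}R(z)$$
gives the stated estimate in the upper half plane, and adjoints give it in the lower one. It follows that the spectral measure of every vector in $L^q\cap L^2$ is absolutely continuous on $(0,\infty)$. It also follows that $|V|^{1/2}$ is Kato smooth on $I$ for both $L$ and $L+V$. By \cite[Theorem XIII.31]{RS}, the wave operators on $I$ exist and are complete. Both operators have essential spectrum $[0,\infty)$, so exhausting $(0,\infty)$ by such intervals finishes the proof.
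\end{proof}

\appendix

\section{Horospherical coordinates}

\begin{lemma}\label{lem:separate}
There is a constant $C_0$ with the following property. Let $x,y\in X$, let $\alpha$ be a positive root, and put $b=\alpha\cdot(a(x)-a(y))$. Then some one-parameter subgroup $\nu_\theta$ of $N$ moves $y$ at unit speed and satisfies $d(\nu_\theta x,x)\geq1$ for $|\theta|\geq C_0e^{-b}$.
\end{lemma}

\begin{proof}
Write $x=g_xo$ and $y=g_yo$ with $g_x,g_y\in N\exp\fa$. Take a root vector $Z$ for $\alpha$ such that $\exp(\theta Z)o$ has unit speed, and let $\nu_\theta=g_y\exp(\theta Z)g_y^{-1}$. This subgroup moves $y$ at unit speed. Moreover
$$d(\nu_\theta x,x)=d(\exp(\theta Z')o,o),\qquad Z'=\operatorname{Ad}(g_x^{-1}g_y)Z\in\fn .$$
We have $g_x^{-1}g_y=\exp(a(x))\,\nu\exp(-a(y))$ for some $\nu\in N$, and $\operatorname{Ad}(\nu)$ changes $Z$ only by vectors in higher root spaces. So the $\alpha$-component of $Z'$ is $e^bZ$, and $|Z'|\geq e^b|Z|$. The claim follows because $Z'\mapsto\exp(Z')o$ is a proper map on $\fn$.
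\end{proof}

\begin{lemma}\label{lem:cover}
For every $\delta>0$ there are finitely many $k_i\in K$, finitely many unit vectors $h_j\in\fa^+$, and a constant $C$ such that
$$(1-\delta)\,r(x)\leq\max_{i,j}h_j\cdot a(k_ix)+C\qquad\mbox{for all }x\in X.$$
\end{lemma}

\begin{proof}
Let $\bar N$ be the subgroup opposite to $N$. By the Bruhat decomposition, every $k$ in a small neighbourhood $U$ of the identity of $K$ can be written as $k=\nu\exp(v)m\bar\nu$. Here $\nu\in N$, the element $m\in K$ centralizes $\fa$, and $v\in\fa$ and $\bar\nu\in\bar N$ stay bounded. Then
$$k\exp(-x^+)o=\nu\exp(v-x^+)\,m\,\big(\exp(x^+)\bar\nu\exp(-x^+)\big)o .$$
The conjugate of $\bar\nu$ stays bounded because $x^+\in\overline{\fa^+}$. So this point is at bounded distance from $\nu\exp(v-x^+)o$, and $a(k\exp(-x^+)o)=x^++O(1)$.

Choose the $k_i$ so that the sets $k_i^{-1}U$ cover $K$. For each $x$, some $i$ then has $a(k_ix)=x^++O(1)$. It remains to choose the $h_j$ so that $\max_jh_j\cdot v\geq(1-\delta)|v|$ on $\overline{\fa^+}$.
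\end{proof}

\end{document}
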